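\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle\tilde\varphi,#1\rangle}

\title{Yaglom limit for critical branching with saturation:\\ the contact process under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

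\begin{document}
\maketitle

\begin{abstract}
We study non-local branching on a group when each site holds at most one particle, so that families compete and the branching property fails. The contact process is the main example. We prove that the triangle condition alone implies the exact limit theory of a critical branching process. The mean population converges, the probability of survival to time $t$ is asymptotic to a constant over $t$, and the surviving population divided by $t$ is asymptotically exponential. The corresponding limits hold throughout the critical window, and they show that the probability of surviving forever has a finite, positive derivative at the critical point. The triangle condition was known to give critical exponents up to constants, while exact limits required a lace expansion and a small parameter. Our proof uses neither. It applies to the contact process on every regular tree of degree at least three and to the nearest-neighbour contact process in high dimensions.
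\end{abstract}

\section{Introduction and main results}\label{intro}

A critical population dies out, and two classical limits describe how. Write $|X_t|$ for the number of particles at time $t$ and $\zeta$ for the extinction time. Kolmogorov's limit is
\begin{equation}\label{result1}
\lim_{t\to\infty}t\,\P(\zeta>t)=c\in(0,\infty),
\end{equation}
and Yaglom's limit is
\begin{equation}\label{result2}
\mathrm{Law}\big(|X_t|/t\ \big|\ \zeta>t\big)\ \longrightarrow\ \text{an exponential distribution.}
\end{equation}
Motivated by neutron transport, Harris, Horton, Kyprianou and Wang \cite{HHKW} proved both limits for non-local branching on a general state space, assuming that the mean semigroup has Perron--Frobenius behaviour. Their offspring assumptions have since been relaxed \cite{HKMPR,CKM}, and the scaling limit of the genealogy has been found \cite{FR,HP}.

\medskip

In all of these works the particles evolve independently. Real populations interact. For instance, local feedback in a reactor makes neutrons inhibit one another, and it is argued in \cite{DDD} that the resulting transition is of directed percolation type. Once particles interact, neither the critical point nor the eigenfunction is explicit, and the validity of \eqref{result1} and \eqref{result2} becomes a question about critical phenomena. The standard criterion for mean-field behaviour is the triangle condition \cite{AN,BW}, but it has only been known to give estimates up to constants. We show that it gives the exact limits, however strong the interaction.

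\medskip

We now define the model. Let $G$ be an infinite countable group with identity $o$, and let $\cS$ be the family of its finite subsets. The state $X_t\in\cS$ is the set of occupied sites. Each particle dies at rate $\delta>0$. For each non-empty $Z\in\cS$ with $o\notin Z$, a particle at $x$ produces, at rate $\gamma(Z)$, a brood with one child at each site of $xZ$. A child born on an occupied site is lost. The generator is therefore
\begin{equation}\label{generator}
\cL f(A)=\sum_{x\in A}\sum_Z\gamma(Z)\big(f(A\cup xZ)-f(A)\big)+\delta\sum_{x\in A}\big(f(A\setminus\{x\})-f(A)\big).
\end{equation}
Two examples should be kept in mind.

\medskip

\noindent{\bf Contact process:} If all broods are singletons, $X$ is the contact process on a Cayley graph \cite{Liggett}. This includes $\Z^d$ and the regular trees.

\medskip

\noindent{\bf Saturated chain reaction:} General broods allow several children with correlated positions, as in a fission event. Without saturation, $X$ would be a lattice version of the Uchiyama process listed among the examples in \cite{HHKW}.

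\medskip

Our first assumption concerns the broods.

\begin{itemize}
\item[\bf(G1):] {\bf Only finitely many of the rates $\gamma(Z)$ are non-zero, and the union $S$ of the corresponding sets $Z$ generates $G$ as a semigroup.}
\end{itemize}

Let $N_{\max}$ be the largest brood size. The mean population grown from one particle is submultiplicative in time, so it has an exponential growth rate $r(\delta)$. We define the critical death rate by
\[
\delta_c=\inf\{\delta>0:r(\delta)<0\}.
\]
For $|\eps|\le\delta_c/2$, let $\P^\eps_A$ be the law of the process with death rate $\delta_c-\eps$ started from $A$. We drop the superscript when $\eps=0$, and the subscript when $A=\{o\}$. At criticality, put
\[
\psi_t[f](A)=\E_A[f(X_t)],\qquad \tau_t(x,y)=\P_{\{x\}}(y\in X_t),\qquad m(t)=\E|X_t|.
\]
Our second and last assumption is the triangle condition.

\begin{itemize}
\item[\bf(G2):] $\displaystyle\int_0^\infty\!\!\int_0^\infty\sum_{x,y\in G}\tau_s(o,x)\,\tau_t(x,y)\,\tau_{s+t}(o,y)\,\dd s\,\dd t<\infty.$
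\end{itemize}

\begin{remark}[Criticality]\rm
We check in Section \ref{evolution} that $0<\delta_c<\infty$ and $r(\delta_c)=0$. This is the analogue of the zero leading eigenvalue in \cite{HHKW}. For the contact process, $\delta_c$ is known to be the threshold for global survival \cite{BG,AJ}. Under (G2), the same follows for general broods from the theorems below.\hfill$\diamond$
\end{remark}

Let $\cV$ be the space of \emph{local functionals}, that is, functions of the form
\[
f(A)=\sum_{x\in A}\Phi(x^{-1}A\cap U),
\]
where $U$ is finite and $\Phi$ is any real function. Examples are $|A|$ and the number of occurrences in $A$ of a given finite pattern. The first result supplies the Perron--Frobenius behaviour that is a hypothesis in \cite{HHKW}. The eigenfunction is no longer a sum over particles.

\begin{theorem}[Perron--Frobenius limit]\label{PF}
Suppose that (G1) and (G2) hold. There is a function $\varphi$ on $\cS$, with $\varphi(\emptyset)=0$, $1\le\varphi(A)\le|A|$ for $A\ne\emptyset$, and $\psi_t[\varphi]=\varphi$, which has the following property. For each $f\in\cV$ there is a number $\av f$ such that, for all $A\in\cS$,
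\begin{equation}\label{PFlimit}
\lim_{t\to\infty}\psi_t[f](A)=\av f\varphi(A),\qquad
\lim_{t\to\infty}\E_A\big|f(X_t)-\av f\varphi(X_t)\big|=0.
\end{equation}
In particular, $m_\infty=\lim_{t\to\infty}m(t)$ exists in $[1,\infty)$. The limits \eqref{PFlimit} also hold when $f$ is one of
\begin{align*}
\Pi(A)&=\sum_{x\in A}\big(\varphi(A)-\varphi(A\setminus\{x\})\big),\\
\Gamma(A)&=\delta_c\sum_{x\in A}\big(\varphi(A)-\varphi(A\setminus\{x\})\big)^2+\sum_{x\in A}\sum_Z\gamma(Z)\big(\varphi(A\cup xZ)-\varphi(A)\big)^2,
\end{align*}
and the constants $b=\av\Pi$ and $\Sigma=\av\Gamma$ lie in $(0,\infty)$.
\end{theorem}

The constant $\Sigma$ is an effective branching variance. The constant $b$ converts a change in the death rate into a change in the growth rate. For $\beta\in\mathbb R$, put
\[
\rho(\beta)=\frac\Sigma2\int_0^1\e^{b\beta s}\,\dd s.
\]

\begin{theorem}[Kolmogorov limit]\label{Kolmogorov}
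Suppose that (G1) and (G2) hold. For every $A\in\cS$,
\[
\lim_{t\to\infty}t\,\P_A(\zeta>t)=\frac{2\varphi(A)}{\Sigma}.
\]
More generally, if $t\to\infty$ and $\eps t\to\beta\in\mathbb R$, then $t\,\P^\eps_A(\zeta>t)\to\varphi(A)\e^{b\beta}/\rho(\beta)$.
\end{theorem}

\begin{theorem}[Yaglom limit]\label{Yaglom}
Suppose that (G1) and (G2) hold. For non-empty $A\in\cS$, non-negative $f\in\cV$ and $\lambda\ge0$,
\[
\lim_{t\to\infty}\E_A\Big[\exp\Big(-\lambda\frac{f(X_t)}t\Big)\,\Big|\,\zeta>t\Big]=\frac1{1+\lambda\av f\Sigma/2}.
\]
Under $\P^\eps_A$ with $\eps t\to\beta\in\mathbb R$, the same holds with $\rho(\beta)$ in place of $\Sigma/2$.
\end{theorem}

The three constants $m_\infty$, $b$ and $\Sigma$ also determine the leading behaviour of the phase transition.

\begin{theorem}[Critical amplitudes]\label{amplitudes}
Suppose that (G1) and (G2) hold. For non-empty $A\in\cS$, as $\eps\downarrow0$ and $n\to\infty$,
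\begin{align}
\P_A^\eps(\zeta=\infty)&\sim\varphi(A)\,\frac{2b}{\Sigma}\,\eps,\label{amp1}\\
\int_0^\infty\E_A^{-\eps}|X_t|\,\dd t&\sim\varphi(A)\,\frac{m_\infty}{b\,\eps},\label{amp2}\\
\P_A\Big(\int_0^\infty|X_t|\,\dd t>n\Big)&\sim\varphi(A)\sqrt{\frac{2m_\infty}{\pi\Sigma n}}.\label{amp3}
\end{align}
\end{theorem}

We compare these statements with the closest earlier results for interacting systems.

\medskip

\noindent{\bf Consequences of the triangle condition:} Barsky and Wu \cite{BW}, following Aizenman and Newman \cite{AN}, deduced the mean-field values of the critical exponents of the contact process. Their conclusions are upper and lower bounds with different constants. Theorem \ref{amplitudes} gives asymptotic equivalents.

\medskip

\noindent{\bf Euclidean lattices:} For sufficiently spread-out contact processes in dimension $d>4$, van der Hofstad and Sakai \cite{HS1,HS2} found the limits of the correlation functions by the lace expansion. Van der Hofstad and Holmes \cite{HH} deduced \eqref{result1} and \eqref{result2} from these limits. For oriented percolation, \eqref{result1} goes back to \cite{HHS}. Our proof needs only the triangle bound of Sakai \cite{Sakai}, so it also covers the nearest-neighbour model in high dimensions. We know of no earlier proof of \eqref{amp1}, even in the spread-out case.

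\medskip

\noindent{\bf Regular trees:} Morrow, Schinazi and Zhang \cite{MSZ} showed that the critical mean is bounded. Wu \cite{Wu} and Schonmann \cite{Sch1} proved the triangle condition. On the tree of degree three there is no small parameter, and to our knowledge \eqref{result1}, \eqref{result2} and the convergence of $m(t)$ are all new there.

\medskip

\noindent{\bf General groups:} Swart \cite{Swart1} constructed eigenmeasures and eigenfunctions for the contact process on any countable group. Sturm and Swart \cite{SS} proved uniqueness and convergence in the subcritical phase. Theorem \ref{PF} gives convergence at the critical point.

\medskip

Our results have two limitations. They say nothing about $\Z^d$ with $d\le4$, where (G2) is expected to fail. They also do not give a spatial scaling limit, which the lace expansion does provide for spread-out models.

\medskip

Section \ref{evolution} collects the basic tools, and Section \ref{approach} outlines the three steps of the proof. Section \ref{spine} contains the only use of (G2). The three steps occupy Sections \ref{step1}, \ref{step2} and \ref{step3}. Section \ref{contact} lists models to which the theorems apply.

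\section{Evolution equations}\label{evolution}

Throughout, $U$ is a finite subset of $G$ containing $o$. Constants $C$ may depend on the model and on fixed data such as $A$, $B$, $K$, but not on $U$, $\eps$ or time. Put
\[
a(x,y)=\sum_Z\gamma(Z)\one_{\{y\in xZ\}},\qquad |a|=\sum_ya(o,y),\qquad\theta(t)=\P(\zeta>t).
\]
The process is dominated by a branching process with bounded offspring. Hence the mean population from one particle is at most $\e^{(|a|-\delta)t}$, and Dynkin's formula applies to functions of polynomial growth in $|A|$.

\subsection{Graphical representation}

On each line $\{x\}\times[0,\infty)$, place independent Poisson processes of death marks, at rate $\delta$, and of brood marks of type $Z$, at rate $\gamma(Z)$. A brood mark of type $Z$ at $x$ carries an arrow to each site of $xZ$. An \emph{open path} is a right-continuous $G$-valued step function of time that jumps only along arrows and meets no death mark. Write $(x,s)\to(y,t)$ if an open path joins these two points, and set
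\[
X^A_t=\{y:A\times\{0\}\to(y,t)\},\qquad \hat X^B_t=\{x:(x,0)\to B\times\{t\}\}.
\]
Then $X^A$ is the process started from $A$. Moreover $X_t^{A\cup F}=X_t^A\cup X_t^F$, and $X^A_t$ meets $B$ if and only if $A$ meets $\hat X^B_t$.

We use two standard inequalities.
\begin{itemize}
\item The \emph{Harris--FKG inequality}: bounded functions that increase with the brood marks and decrease with the death marks are positively correlated.
\item The \emph{BK inequality}: for $i=1,2$, let $E_i$ be the event that some open path on a given time interval lies in prescribed sets at finitely many prescribed times. The probability that $E_1$ and $E_2$ are realised by two paths that are never at the same site at the same time is at most $\P(E_1)\P(E_2)$.
\end{itemize}
Both follow from their versions for Bernoulli variables by restricting to finitely many sites and discretising time, as in \cite{BG}. For the second, note that the two paths cannot share a brood mark.

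\begin{lemma}\label{compare}
Let $E$ be the event that there exist $k$ open paths whose trajectories satisfy a given constraint. Raising the death rate by $\eps>0$ on a time interval of length $t$ multiplies the probability of $E$ by a factor in $[\e^{-k\eps t},1]$.
\end{lemma}

\begin{proof}
Select $k$ paths realising $E$, then add independent death marks at rate $\eps$. They miss the selected paths with probability at least $\e^{-k\eps t}$.
\end{proof}

In particular,
\begin{equation}\label{window}
\E^\eps_A|X_t|\le\e^{|\eps|t}|A|\,m(t),\qquad \P^\eps_A(\zeta>t)\le\e^{|\eps|t}|A|\,\theta(t).
\end{equation}
The same lemma shows that $r$ is non-increasing and $1$-Lipschitz. Clearly $\delta_c\le|a|$. Also $\delta_c>0$, because $X$ dominates a one-sided contact process along an infinite self-avoiding path with steps in $S$, and that process survives for small $\delta$ \cite{Liggett}. Hence $r(\delta_c)=0$, and submultiplicativity gives
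\begin{equation}\label{subexp}
1\le m(t)=\e^{o(t)}.
\end{equation}

By (G1), any non-empty $A\in\cS$ can be reached from $\{o\}$ by finitely many births and deaths, both forwards and backwards in time. Therefore
\begin{equation}\label{irreducible}
\inf_{|\eps|\le\delta_c/2}\P^\eps(X_1=A)>0,\qquad \P\big(\hat X_1^{\{o\}}=A\big)>0.
\end{equation}

\begin{lemma}\label{noise}
Suppose that $|g(A\cup\{x\})-g(A)|\le1$ for all $A$ and $x$. For each $s\ge0$ there is a constant $C_s$ such that, for all $A$ and $\eps$,
\[
\E^\eps_A\big|g(X_s)-\psi_s[g](A)\big|\le C_s\big(|A|^{1/2}+|\eps||A|\big).
\]
\end{lemma}

\begin{proof}
Put $g_t(A)=\E^\eps_A[g(X_t)]$. For $t\le s$, adding a particle to $A$ changes $g_t(A)$ by at most $\e^{|a|s}$. The martingale $(g_{s-t}(X_t),t\le s)$ is purely discontinuous. Its jumps are at most $N_{\max}\e^{|a|s}$ in size and occur at rate at most $C|X_t|$. So $g(X_s)$ has variance at most $C_s|A|$. Next couple the processes with death rates $\delta_c$ and $\delta_c-\eps$ monotonically. By Lemma \ref{compare}, at time $s$ they differ in at most $|\eps|s\,\e^{|a|s}|A|$ sites on average. This bounds $|g_s(A)-\psi_s[g](A)|$.
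\end{proof}

\subsection{A substitute for additivity}

For $u:\cS\to\mathbb R$, define
\[
\partial_xu(F)=u(F\cup\{x\})-u(F),\qquad D_u(x,F)=u(\{x\})-\partial_xu(F).
\]
Thus $D_u(x,F)$ is the value that $x$ loses through the presence of $F$. Let $\cC$ be the class of left-invariant functions $u$ with $u(\emptyset)=0$ such that, for all $x$, $F$ and $F'$,
\begin{equation}\label{cone}
0\le\partial_xu(F\cup F')\le\partial_xu(F)\le\partial_xu(F\cup F')+D_u(x,F').
\end{equation}
Each $u\in\cC$ is increasing and subadditive, and $D_u(x,F)$ is non-negative and increasing in $F$. The inequalities \eqref{cone} are linear in $u$, and they hold for each function $A\mapsto\one_{\{A\cap B\ne\emptyset\}}$. So $\cC$ is closed under positive mixtures and pointwise limits. For $B\in\cS$ it contains
\[
u^B_t(A)=\sum_{z\in G}\P_A(X_t\cap zB\ne\emptyset)=\sum_{z\in G}\P\big(A\cap\hat X_t^{zB}\ne\emptyset\big).
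\]
These functions satisfy
\[
u^B_{s+t}=\psi_s[u^B_t],\qquad u_t^B(A)\le|A||B|\,m(t).
\]
By inclusion--exclusion, a function of $F\subset U$ that vanishes at $\emptyset$ is a linear combination of the functions $\one_{\{F\cap B\ne\emptyset\}}$ with $B\subset U$. Hence the $u^B_0$ span $\cV$.

We write $m_t(A)=u_t^{\{o\}}(A)=\E_A|X_t|$. Directly from the definitions, and by conditioning on the last unit of time,
\begin{align}
D_{m_t}(x,F)&=\sum_y\P\big((x,0)\to(y,t),\ F\times\{0\}\to(y,t)\big),\label{Dm}\\
m_{t+1}&=\sum_B\P\big(\hat X_1^{\{o\}}=B\big)\,u^B_t.\label{mixture}
\end{align}

The total value lost through distant particles is
\[
R_Uu(A)=\sum_{x\in A}D_u(x,A\setminus xU).
\]
For $u\in\cC$ this is increasing in $A$. When it is small, $u(A)$ is nearly determined by the values of $u$ on subsets of $U$.

\begin{lemma}\label{local}
For $u,u'\in\cC$ and $A\in\cS$,
\[
|u(A)-u'(A)|\le R_Uu(A)+R_Uu'(A)+2|A|\max_{F\subset U}|u(F)-u'(F)|.
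\]
\end{lemma}

\begin{proof}
Order $A$, and let $A_x$ be the set of points preceding $x$. Then $u(A)=\sum_{x\in A}\partial_xu(A_x)$. By \eqref{cone}, replacing $A_x$ by $A_x\cap xU$ changes the $x$-th term by at most $D_u(x,A\setminus xU)$. Do the same for $u'$, and compare the new terms using left-invariance.
\end{proof}

\section{Three step approach to the Yaglom limit}\label{approach}

The whole argument rests on one estimate, proved in Section \ref{spine}: the mean of $R_Um_t(X_s)$ is small for large $U$, uniformly in $s$ and $t$. It is a diagrammatic bound in the manner of \cite{AN,BW}. From it we obtain the boundedness of $m$ and a harmonic function $\varphi$. The function $\varphi$ is constructed by time averaging, as in \cite{Swart1}.

\subsection{Step 1}
The main new point is the proof of Theorem \ref{PF}. The process has no regeneration times at a positive rate, because a particle always has distant relatives. We therefore use approximate regenerations, in the spirit of the splitting method of \cite{AthNey,Nummelin}: a particle is removed when it is alone in its $U$-neighbourhood. Such events may be extremely rare when $U$ is large. This does no harm, because the error they cause is small \emph{per removed particle}. The result is a one-sided bound on $u^B_t$, and a maximum principle turns it into convergence.

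\subsection{Step 2}
By Step 1, the drift and the variance of $\varphi(X_t)$ are asymptotically proportional to $\varphi(X_t)$. Its Laplace transform therefore follows the Riccati equation of Feller's diffusion. As in \cite{HHKW}, we first bound the survival probability by $C/t$ and then identify the constant. The coarse bound adapts the recursion of Kozma and Nachmias \cite{KN}, which was also used in \cite{HH}.

\subsection{Step 3}
Theorems \ref{Yaglom} and \ref{amplitudes} follow from Step 2. To pass from survival over the critical window to survival forever, we use an exponential supermartingale introduced by Swart \cite{Swart2}.

\section{Localisation of the spine}\label{spine}

In place of a single spine, we have the union of all open paths joining two space-time points. The next lemma says that its cross-section at an intermediate time is unlikely to be wide. Put $m^*(t)=\max_{s\le t}m(s)$.

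\begin{lemma}\label{overlap}
There are numbers $\eta(U)$, decreasing to $0$ as $U\uparrow G$, such that for all $s,t\ge0$,
\[
\E^\eps\big[R_Um_t(X_s)\big]\le\eta(U)\,\e^{2|\eps|s}\,m^*(s)\,m^*(t).
\]
\end{lemma}

\begin{proof}
Let $E_{x,y}$ be the event that there are open paths $\pi_1,\pi_2$ from $(o,0)$ to $(y,s+t)$ with $\pi_1(s)=x$ and $\pi_2(s)\notin xU$. By \eqref{Dm}, the left-hand side is the sum over $x,y$ of the probability of $E_{x,y}$, where the death rate is $\delta_c-\eps$ before time $s$ and $\delta_c$ afterwards. By Lemma \ref{compare} with $k=2$, it suffices to treat $\eps=0$.

The two paths differ at time $s$. Let $[s-s',s+t')$ be the maximal interval containing $s$ on which they differ, and put $\bar S=S\cup\{o\}$. At time $s-s'$ there is a brood mark at their common site $v$, after which they are at sites $v_1,v_2\in v\bar S$. At time $s+t'$ they arrive at a common site $w$ from sites $w_1,w_2\in w\bar S^{-1}$, and there is a brood mark at $w_1$ or $w_2$.

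Sum over these two marks using the Mecke formula \cite[Chapter 4]{LP}. The three time intervals they delimit are independent. Apply the BK inequality on the middle one. With $\bar\gamma=\sum_Z\gamma(Z)$, we obtain
\[
\P(E_{x,y})\le2\bar\gamma^2\int_0^s\!\!\int_0^t\sum_{v,w,v_i,w_i}\tau_{s-s'}(o,v)\,\tau_{s'}(v_1,x)\,\tau_{t'}(x,w_1)\,\tau^{x,U}_{s',t'}(v_2,w_2)\,\tau_{t-t'}(w,y)\,\dd t'\,\dd s'.
\]
Here $\tau^{x,U}_{s',t'}(v_2,w_2)$ is the probability that some open path from $(v_2,0)$ to $(w_2,s'+t')$ is outside $xU$ at time $s'$. Summing over $y$ gives a factor $m(t-t')$. Summing over $x$, translating by $v^{-1}$ and then summing over $v$ gives a factor $m(s-s')$. This proves the bound with
\[
\eta(U)=2\bar\gamma^2\int_0^\infty\!\!\int_0^\infty\sum_{x,w}\ \sum_{v_1,v_2\in\bar S}\ \sum_{w_1,w_2\in w\bar S^{-1}}\tau_{s'}(v_1,x)\,\tau_{t'}(x,w_1)\,\tau^{x,U}_{s',t'}(v_2,w_2)\,\dd t'\,\dd s'.
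\]

Each summand decreases to $0$ as $U\uparrow G$, since the population at time $s'$ is finite. To dominate it, note that $\tau^{x,U}_{s',t'}\le\tau_{s'+t'}$, that $\tau_1(o,v_i)$ and $\tau_1(w_i,w)$ are bounded below, and that $\tau_{s+t}(x,z)\ge\tau_s(x,y)\tau_t(y,z)$ for every $y$. The summand is therefore at most
\[
C\,\tau_{s'+1}(o,x)\,\tau_{t'+1}(x,w)\,\tau_{s'+t'+2}(o,w).
\]
By (G2) and dominated convergence, $\eta(U)\to0$.
\end{proof}

\begin{lemma}\label{bounded}
We have $M:=\sup_tm(t)<\infty$, and $\theta(t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
For any sets $A$ and $B$,
\[
|U|\,\one_{\{A\cap B\ne\emptyset\}}\ge\#\{x\in A\cap B:A\cap B\subset xU\}.
\]
Take $B=\hat X_t^{\{y\}}$, take expectations and sum over $y$. This gives $|U|\,m_t(A)\ge|A|\,m(t)-R_Um_t(A)$. Fix $U$ with $\eta(U)\le1/2$, and average over $A$ with the law of $X_t$. By Lemma \ref{overlap},
\[
|U|\,m(2t)\ge m(t)^2-\tfrac12m^*(t)^2.
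\]
Applying this at a time where the maximum $m^*(t)$ is attained gives $m^*(2t)\ge m^*(t)^2/(2|U|)$. If $m^*(t)>2|U|$ for some $t$, iteration yields exponential growth, contrary to \eqref{subexp}. So $M\le2|U|$.

From any state with at most $k$ particles, the probability of extinction within one unit of time is bounded below. Hence $|X_n|\to\infty$ almost surely on $\{\zeta=\infty\}$, along integers $n$. By Fatou's lemma this event is null.
\end{proof}

Since $\cS$ is countable, we may fix a sequence $T_j\to\infty$ along which
\[
\varphi(A)=\lim_{j\to\infty}\frac{\int_0^{T_j}m_t(A)\,\dd t}{\int_0^{T_j}m(t)\,\dd t}
\]
exists for every $A$. Then $\varphi\in\cC$ and $\varphi(\{o\})=1$, so $1\le\varphi(A)\le|A|$ for $A\ne\emptyset$. Because $m\ge1$ and $m_t(A)\le M|A|$, replacing $m_t$ by $m_{t+s}$ in the numerator does not change the limit. Dominated convergence then gives $\psi_s[\varphi]=\varphi$.

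\begin{lemma}\label{remote}
\begin{enumerate}
\item[(i)] Fix $A,B\in\cS$. For all $s,t\ge0$,
\[
\E^\eps_A\big[R_Uu^B_t(X_s)\big]+\E^\eps_A\big[R_U\varphi(X_s)\big]\le C\e^{2|\eps|s}\eta(U).
\]
\item[(ii)] For all $x\in G$, $y\in xS$ and $F\in\cS$, we have $D_\varphi(y,F)\le CD_\varphi(x,F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{irreducible}, $\E^\eps_A[g(X_s)]\le C\,\E^\eps[g(X_{s+1})]$ for every $g\ge0$. By \eqref{irreducible} and \eqref{mixture}, $R_Uu^B_t\le CR_Um_{t+1}$. The bound for $u^B_t$ now follows from Lemmas \ref{overlap} and \ref{bounded}. The bound for $\varphi$ follows by averaging in $t$ and applying Fatou's lemma.

(ii) Fix $z$ and condition on the marks after time $1$. Suppose that $(y,1)$ and some $(x',1)$ with $x'\in F$ are both joined to $(z,t+1)$. Suppose also that $(x,0)\to(y,1)$ and that $x'$ has no death mark before time $1$. Then $(x,0)$ and $F\times\{0\}$ are both joined to $(z,t+1)$. The Harris--FKG inequality and \eqref{Dm} give
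\[
D_{m_{t+1}}(x,F)\ge\e^{-\delta_c}\tau_1(x,y)\,D_{m_t}(y,F).
\]
Now average in $t$.
\end{proof}

\section{Step 1: Proof of Theorem \ref{PF}}\label{step1}

We divide the proof into four blocks. The first three take place at criticality.

\medskip

\noindent{\it{\bf Block 1:} Isolating particles.}

\medskip

Let $\mathcal E_x$ be the event that, during the time interval $[0,1]$,
\begin{enumerate}
\item[(a)] there is no death mark at $x$;
\item[(b)] no arrow points to a site of $xU$, and every site of $xU\setminus\{x\}$ has a death mark.
\end{enumerate}
Its probability $p=p(U)$ is positive and does not depend on $x$. For $F\in\cS$, let $I$ be the set of $x\in F$ for which $\mathcal E_x$ occurs. Then $X^F_1\cap xU=\{x\}$ for every $x\in I$.

\begin{lemma}\label{isolate}
We have $\E|I|=p|F|$ and
\[
\E\sum_{x\in I}\partial_x\varphi\big(X_1^F\setminus\{x\}\big)\ \ge\ p|F|-p\,\e^{\delta_c}\,\E_F\big[R_U\varphi(X_1)\big].
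\]
\end{lemma}

\begin{proof}
The first claim is clear. For $x\in I$, the summand equals $1-D_\varphi(x,X^F_1\setminus xU)$. Condition on (a), which implies $x\in X_1^F$ when $x\in F$. The event (b) is decreasing and has probability $p\,\e^{\delta_c}$, whereas $D_\varphi(x,X^F_1\setminus xU)$ is increasing. By the Harris--FKG inequality, for $x\in F$,
\[
\E\big[\one_{\mathcal E_x}D_\varphi(x,X^F_1\setminus xU)\big]\le p\,\e^{\delta_c}\,\E\big[\one_{\{x\in X_1^F\}}D_\varphi(x,X^F_1\setminus xU)\big].
\]
Sum over $x\in F$.
\end{proof}

It is essential that the error term carries the factor $p$.

\medskip

\noindent{\it{\bf Block 2:} A one-sided bound.}

\medskip

Fix $B\in\cS$. Write $u_t=u^B_t$ and $c=\limsup_{t\to\infty}u_t(\{o\})$, so that $c\le|B|M$. We claim that
\begin{equation}\label{onesided}
\limsup_{t\to\infty}u_t(A)\le c\,\varphi(A),\qquad A\in\cS.
\end{equation}

Define a pruned process on the graphical representation, starting from $Y_0=A$. Given $Y_{k-1}$, let $Y_k'$ be the set of sites at time $k$ that are reached from $Y_{k-1}\times\{k-1\}$. Let $I_k\subset Y_k'$ be the set of points of $Y_{k-1}$ that are isolated during $[k-1,k]$ in the sense of Block 1. Put $Y_k=Y_k'\setminus I_k$. Note that $Y_k'\subset X^A_k$ and $\E|I_k|=p\,\E|Y_{k-1}|$.

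By \eqref{cone},
\[
\varphi(Y_k')-\varphi(Y_k)\ge\sum_{x\in I_k}\partial_x\varphi(Y_k'\setminus\{x\}).
\]
We also have $R_U\varphi(Y_k')\le R_U\varphi(X_k^A)$. Harmonicity of $\varphi$ and Lemmas \ref{isolate} and \ref{remote}(i) therefore give
\[
\E\varphi(Y_{k-1})=\E\varphi(Y_k')\ge\E\varphi(Y_k)+\E|I_k|-Cp\,\eta(U).
\]
Let $K\ge1$ and $n=\lceil K/p\rceil$, so that $K\le np\le2K$. Summing over $k\le n$ yields
\begin{equation}\label{harvest}
p\sum_{k=0}^{n-1}\E|Y_k|=\sum_{k=1}^n\E|I_k|\le\varphi(A)+2CK\eta(U)=:H.
\end{equation}
In particular, $\E|Y_{n_0}|\le H/K$ for some $n_0<n$.

In the other direction, the Markov property and subadditivity give, for $t\ge k$,
\[
\E u_{t-k+1}(Y_{k-1})=\E u_{t-k}(Y_k')\le\E u_{t-k}(Y_k)+u_{t-k}(\{o\})\,\E|I_k|.
\]
Sum over $k\le n_0$ and let $t\to\infty$. By \eqref{harvest},
\[
\limsup_{t\to\infty}u_t(A)\le|B|M\,\E|Y_{n_0}|+c\sum_{k=1}^{n_0}\E|I_k|\le H\Big(c+\frac{|B|M}K\Big).
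\]
Letting $U\uparrow G$, and then $K\to\infty$, proves \eqref{onesided}.

\medskip

\noindent{\it{\bf Block 3:} Convergence of the mean.}

\medskip

Let $t_j\to\infty$ be any sequence such that $u_{t_j+1}(\{o\})\to c$, and let $u_\infty$ be any pointwise limit point of $(u_{t_j})$. By dominated convergence,
\[
\E[u_\infty(X_1)]=c=\E[c\,\varphi(X_1)].
\]
By \eqref{onesided} we have $u_\infty\le c\varphi$, and by \eqref{irreducible} the law of $X_1$ charges every non-empty finite set. So $u_\infty=c\varphi$. It follows that $u_{t_j}\to c\varphi$ pointwise.

Now Lemmas \ref{local} and \ref{remote}(i) give, for every $s\ge0$,
\[
|u_{t_j+s}(\{o\})-c|\le\E\big|u_{t_j}(X_s)-c\varphi(X_s)\big|\le C\eta(U)+2M\max_{F\subset U}|u_{t_j}(F)-c\varphi(F)|.
\]
The right-hand side does not depend on $s$, and we can make it small by choosing first $U$ and then $j$. Hence $u_t(\{o\})\to c$ as $t\to\infty$. Every sequence $t_j\to\infty$ is therefore admissible above, and $u_t\to c\varphi$ pointwise. Since the $u_0^B$ span $\cV$, this proves the first limit in \eqref{PFlimit} for $f\in\cV$.

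\medskip

\noindent{\it{\bf Block 4:} The law of large numbers.}

\medskip

We prove the rest of the theorem in a form that is uniform over the critical window.

\begin{prop}\label{LLN}
Let $f\in\cV\cup\{\Pi,\Gamma\}$. The limit $\av f=\lim_{t\to\infty}\E[f(X_t)]$ exists, and for all $A\in\cS$ and $K<\infty$,
\[
\lim_{t\to\infty}\ \sup_{|\eps|\le K/t}\E^\eps_A\big|f(X_t)-\av f\varphi(X_t)\big|=0.
\]
\end{prop}

\begin{proof}
For $f\in\cV$ it suffices to take $f=u^B_0$. Put $c=\av f$ and $g=f-c\varphi$. Adding a particle changes $g$ by at most $|B|+c$, and $\psi_s[g]=u^B_s-c\varphi$. Fix $s$. By Lemma \ref{noise} and the Markov property at time $t-s$,
\[
\E^\eps_A|g(X_t)|\le\E_A^\eps\big|u^B_s(X_{t-s})-c\varphi(X_{t-s})\big|+C_s\,\E^\eps_A\big[|X_{t-s}|^{1/2}+|\eps||X_{t-s}|\big].
\]
By the Cauchy--Schwarz inequality and \eqref{window}, the last expectation is at most $C(\theta(t-s)^{1/2}+|\eps|)$. This tends to $0$ by Lemma \ref{bounded}. By Lemmas \ref{local} and \ref{remote}(i), the first term on the right is at most
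\[
C\eta(U)+C\max_{F\subset U}|u^B_s(F)-c\varphi(F)|.
\]
Let $t\to\infty$, then $s\to\infty$ using Block 3, and finally $U\uparrow G$.

For $f\in\{\Pi,\Gamma\}$, define $f_U\in\cV$ by replacing $A$ with $A\cap xU$ in the summand indexed by $x$. The increment $\varphi(A)-\varphi(A\setminus\{x\})$ lies in $[0,1]$, and by \eqref{cone} the replacement changes it by at most $D_\varphi(x,A\setminus xU)$. The increment $\varphi(A\cup xZ)-\varphi(A)$ lies in $[0,N_{\max}]$. Adding the points of $xZ$ one at a time shows that it changes by at most $\sum_{y\in xZ}D_\varphi(y,A\setminus xU)$. By Lemma \ref{remote}(ii), we conclude that
\[
|f-f_U|\le CR_U\varphi.
\]
Lemma \ref{remote}(i) now transfers both assertions from $f_U$ to $f$.
\end{proof}

Since $\E_A[\varphi(X_t)]=\varphi(A)$, the proposition gives both limits in \eqref{PFlimit}. It remains to check positivity. By Lemmas \ref{isolate} and \ref{remote}(i),
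\[
\E[\Pi(X_{t+1})]\ge p(U)\big(m(t)-C\eta(U)\big).
\]
Taking $U$ large shows that $b>0$. The Cauchy--Schwarz inequality then gives $\Sigma\ge\delta_cb^2/m_\infty>0$. \qed

\section{Step 2: Proof of Theorem \ref{Kolmogorov}}\label{step2}

Write $\cL^\eps$ for the generator \eqref{generator} with $\delta=\delta_c-\eps$. Harmonicity of $\varphi$ means that $\cL^0\varphi=0$, that is,
\[
\sum_{x\in A}\sum_Z\gamma(Z)\big(\varphi(A\cup xZ)-\varphi(A)\big)=\delta_c\Pi(A).
\]
Consequently
\begin{equation}\label{drift}
\cL^\eps\varphi=\eps\Pi,\qquad \Gamma\le(N_{\max}+1)\delta_c\Pi,\qquad\Pi(A)\le|A|.
\end{equation}
For $0\le\kappa\le1/N_{\max}$, Taylor's formula gives
\begin{equation}\label{taylor}
\e^{\kappa\varphi}\cL^\eps\e^{-\kappa\varphi}=-\kappa\eps\Pi+\tfrac12\kappa^2\Gamma+O\big(\kappa^2(\kappa+|\eps|)|A|\big).
\end{equation}

\begin{prop}\label{Feller}
Fix $A\in\cS$, $\lambda,q\ge0$ and a non-negative $f\in\cV$. If $T\to\infty$ and $\eps T\to\beta\in\mathbb R$, then
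\[
T\,\E^\eps_A\Big[1-\exp\Big(-\frac\lambda Tf(X_T)-\frac q{T^2}\int_0^T|X_s|\,\dd s\Big)\Big]\longrightarrow\varphi(A)\,v(1),
\]
where $v'=qm_\infty+b\beta v-\frac12\Sigma v^2$ and $v(0)=\lambda\av f$. In particular, when $q=0$,
\begin{equation}\label{riccati}
v(1)=\frac{\lambda\av f\,\e^{b\beta}}{1+\lambda\av f\rho(\beta)}.
\end{equation}
\end{prop}

\begin{proof}
The function $v$ is non-negative and bounded on $[0,1]$. Put $\kappa(s)=v(1-s/T)/T$ and
\[
H_s=\exp\Big(-\kappa(s)\varphi(X_s)-\frac q{T^2}\int_0^s|X_{s'}|\,\dd s'\Big)\in(0,1].
\]
By \eqref{taylor} and the equation for $v$, the drift of $H_s$ is $H_s$ multiplied by
\[
\frac q{T^2}\big(m_\infty\varphi-|X_s|\big)+\kappa\Big(\frac{b\beta}T\varphi-\eps\Pi\Big)+\frac{\kappa^2}2\big(\Gamma-\Sigma\varphi\big)+O\big(T^{-3}|X_s|\big),
\]
where all functionals are evaluated at $X_s$. By Proposition \ref{LLN} and \eqref{window}, the mean absolute value of this expression is $O(T^{-2})$ on $[0,T]$. It is $o(T^{-2})$ at $s=uT$ for each fixed $u\in(0,1]$. Dominated convergence gives $\E^\eps_A[H_T]=H_0+o(1/T)$, and $T(1-H_0)\to\varphi(A)v(1)$.

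By Proposition \ref{LLN}, replacing $\av f\varphi(X_T)$ by $f(X_T)$ in $H_T$ changes its expectation by $o(1/T)$. Finally, \eqref{riccati} follows by solving the linear equation satisfied by $1/v$.
\end{proof}

Proposition \ref{Feller} does not detect surviving populations of size $o(T)$. The next lemma is what rules them out.

\begin{lemma}\label{coarse}
We have $\sup_{t>0}t\,\theta(t)<\infty$.
\end{lemma}

\begin{proof}
Under $\P$, the process $\varphi(X_t)$ is a non-negative martingale started from $1$. Its jumps are at most $N_{\max}$, and its predictable quadratic variation is $Q_t=\int_0^t\Gamma(X_s)\dd s$. For $y\ge1$, let $\sigma$ be the first time that $\varphi(X_t)\ge y$. Then $\P(\sigma<\infty)\le1/y$ and
\[
\E[Q_{t\wedge\sigma}]\le\E[\varphi(X_{t\wedge\sigma})^2]\le y+N_{\max}.
\]
Hence $\P(Q_\infty\ge y^2)\le C/y$, and this bound is trivial for $y<1$. Proposition \ref{LLN} shows that
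\[
e(t):=\frac1t\int_t^{2t}\E\Big||X_s|-\frac{m_\infty}\Sigma\Gamma(X_s)\Big|\,\dd s\longrightarrow0.
\]
It follows that, for every real $n>0$,
\[
\P\Big(\int_t^{2t}|X_s|\,\dd s\ge nt\Big)\le\frac C{\sqrt{nt}}+\frac{2e(t)}n.
\]

Off this event, there is a first time in $[t,2t]$ at which $|X_s|\le n$. For survival to time $3t$, the process must be alive at time $t$, and one of these at most $n$ particles must have descendants for a further time $t$. By the strong Markov property,
\[
\theta(3t)\le\frac C{\sqrt{nt}}+\frac{2e(t)}n+n\,\theta(t)^2.
\]
Choose $n=1/(12\theta(t))$ and put $x(t)=t\theta(t)$. Then
\[
x(3t)\le C'\sqrt{x(t)}+\big(72e(t)+\tfrac14\big)x(t).
\]
For large $t$ the last bracket is at most $1/2$, so $x(3t)\le\max\{x(t),4C'^2\}$. As $x(t)\le t$, the function $x$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Kolmogorov}]
Let $T\to\infty$ with $\eps T\to\beta$. Apply \eqref{riccati} with $f(A)=|A|$ and let $\lambda\to\infty$. This gives
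\[
\liminf T\,\P^\eps_A(\zeta>T)\ge\varphi(A)\,\e^{b\beta}/\rho(\beta).
\]

For the upper bound, fix $\alpha\in(0,1)$ and $L>0$, and put $T'=(1-\alpha)T$. Use the Markov property at time $T'$, then \eqref{window} and Lemma \ref{coarse}, and then the inequality $1\wedge y\le(1-\e^{-Ly})/(1-\e^{-L})$:
\[
\P^\eps_A(\zeta>T)\le\E^\eps_A\Big[1\wedge\frac{C|X_{T'}|}{\alpha T}\Big]\le\frac1{1-\e^{-L}}\,\E^\eps_A\Big[1-\exp\Big(-\frac{LC|X_{T'}|}{\alpha T}\Big)\Big].
\]
The right-hand side of \eqref{riccati} is at most $\e^{b\beta}/\rho(\beta)$, whatever the value of $\lambda$. Hence
\[
\limsup T\,\P^\eps_A(\zeta>T)\le\frac{\varphi(A)\,\e^{b(1-\alpha)\beta}}{(1-\e^{-L})(1-\alpha)\,\rho((1-\alpha)\beta)}.
\]
Let $L\to\infty$ and $\alpha\to0$.
\end{proof}

\begin{remark}\rm
By Theorem \ref{Kolmogorov}, \eqref{window} and dominated convergence, for every event $E$ determined by time $s$,
\[
\lim_{t\to\infty}\P_A(E\mid\zeta>t)=\E_A[\varphi(X_s)\one_E]/\varphi(A).
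\]
So the process conditioned to survive forever exists. It is given by the counterpart of the martingale change of measure used in \cite{HHKW}.\hfill$\diamond$
\end{remark}

\section{Step 3: Proof of Theorems \ref{Yaglom} and \ref{amplitudes}}\label{step3}

\begin{proof}[Proof of Theorem \ref{Yaglom}]
Since $f(\emptyset)=0$, Theorem \ref{Kolmogorov} and \eqref{riccati} give
\[
\E^\eps_A\big[1-\e^{-\lambda f(X_t)/t}\,\big|\,\zeta>t\big]=\frac{t\,\E^\eps_A[1-\e^{-\lambda f(X_t)/t}]}{t\,\P^\eps_A(\zeta>t)}\longrightarrow\frac{\lambda\av f\rho(\beta)}{1+\lambda\av f\rho(\beta)}.
\]
This is the claim, as $\rho(0)=\Sigma/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amplitudes}]
We treat the three statements in turn.

\medskip

\noindent{\it Survival forever.} Fix $\beta>0$ and let $T=\beta/\eps$. Here $\rho(\beta)=\Sigma(\e^{b\beta}-1)/(2b\beta)$. Since $\{\zeta=\infty\}\subset\{\zeta>T\}$, Theorem \ref{Kolmogorov} gives
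\[
\limsup_{\eps\downarrow0}\eps^{-1}\P^\eps_A(\zeta=\infty)\le\varphi(A)\,\frac{2b}{\Sigma(1-\e^{-b\beta})}.
\]

For the lower bound, put $c_0=1/((N_{\max}+1)\delta_c)$ and $\kappa=c_0\eps$. We have $\e^{-z}-1+z\le z^2$ for $|z|\le1$. Together with \eqref{drift}, this gives
\[
\e^{\kappa\varphi}\cL^\eps\e^{-\kappa\varphi}\le-\kappa\eps\Pi+\kappa^2\Gamma\le0.
\]
So $\e^{-\kappa\varphi(X_t)}$ is a supermartingale, equal to $1$ after extinction. Hence $\P^\eps_F(\zeta<\infty)\le\e^{-\kappa\varphi(F)}$ for every $F\in\cS$. By the Markov property at time $T$,
\[
\P^\eps_A(\zeta=\infty)\ge\E^\eps_A\big[1-\e^{-c_0\beta\varphi(X_T)/T}\big].
\]
Proposition \ref{LLN} lets us replace $\varphi(X_T)$ by $|X_T|/m_\infty$, with error $o(1/T)$. Then \eqref{riccati} gives
\[
\liminf_{\eps\downarrow0}\eps^{-1}\P^\eps_A(\zeta=\infty)\ge\varphi(A)\,\frac{c_0\,\e^{b\beta}}{1+c_0\Sigma(\e^{b\beta}-1)/(2b)}.
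\]
As $\beta\to\infty$, both bounds tend to $2b\varphi(A)/\Sigma$. This proves \eqref{amp1}.

\medskip

\noindent{\it Susceptibility.} Put $y_\eps(u)=\E_A^{-\eps}[\varphi(X_{u/\eps})]$. By \eqref{drift}, Proposition \ref{LLN} and dominated convergence,
\[
y_\eps(u)=\varphi(A)-b\int_0^uy_\eps(s)\,\dd s+o(1),
\]
locally uniformly in $u$. Gr\"onwall's inequality gives $y_\eps(u)\to\varphi(A)\e^{-bu}$. By Proposition \ref{LLN} again,
\[
\E_A^{-\eps}|X_{u/\eps}|\to m_\infty\varphi(A)\e^{-bu},\qquad u>0.
\]
Choose $u_0$ with $m_\infty\e^{-bu_0}<1/2$. For small $\eps$, submultiplicativity and monotonicity in the death rate give $\E_A^{-\eps}|X_{u/\eps}|\le|A|M2^{-\lfloor u/u_0\rfloor}$. Integrating in $u$, dominated convergence proves \eqref{amp2}.

\medskip

\noindent{\it Total size.} Let $W=\int_0^\infty|X_t|\dd t$ and fix $K>0$. For $s\downarrow0$, apply Proposition \ref{Feller} with $T=K/\sqrt s$, $q=K^2$ and $\lambda=\eps=0$. Solving the equation for $v$, we find
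\[
s^{-1/2}\,\E_A\Big[1-\exp\Big(-s\int_0^T|X_t|\,\dd t\Big)\Big]\longrightarrow\varphi(A)\sqrt{2m_\infty/\Sigma}\,\tanh\big(K\sqrt{m_\infty\Sigma/2}\big).
\]
Replacing the integral by $W$ changes the left-hand side by at most $s^{-1/2}\P_A(\zeta>T)\le C/K$. Letting $K\to\infty$, we obtain
\[
1-\E_A[\e^{-sW}]\sim\varphi(A)\sqrt{2m_\infty s/\Sigma}.
\]
Karamata's Tauberian theorem \cite[Corollary 8.1.7]{BGT} now gives \eqref{amp3}.
\end{proof}

\section{The contact process and other examples}\label{contact}

We finish with models in which the hypotheses hold. Let $\|a\|$ be the operator norm of the kernel $a$ on $\ell^2(G)$.

\begin{cor}
Theorems \ref{PF}--\ref{amplitudes} hold for each of the following:
\begin{enumerate}
\item[(i)] the nearest-neighbour contact process on any regular tree of degree at least three, at the threshold for global survival;
\item[(ii)] the nearest-neighbour contact process on $\Z^d$ for $d$ sufficiently large, and the sufficiently spread-out contact process on $\Z^d$ for $d>4$;
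\item[(iii)] any model satisfying (G1) with $\|a\|<|a|/2$.
\end{enumerate}
\end{cor}

\begin{proof}
The regular tree of degree $k$ is a Cayley graph of the free product of $k$ copies of $\Z/2\Z$. The triangle condition at the critical point is proved in \cite{Sch1} for (i) and in \cite{Sakai} for (ii). Varying the infection rate, as these papers do, is equivalent to varying the death rate after a change of time scale. Their triangle diagram has a gap at one vertex. Its finiteness implies (G2), because $\tau_t(o,y)\le C\tau_{t+1}(z,y)$ for each fixed $z$, and $\tau_s(o,x)\le C\tau_{s+1}(o,x)$.

For (iii) we use the comparison of isoperimetric and spectral bounds in \cite{Sch2}. Applied to the function $A\mapsto|A|$, the generator \eqref{generator} gives
\[
(|a|-\delta)|A|-\sum_{x,y\in A}a(x,y)\ \ge\ (|a|-\|a\|-\delta)|A|.
\]
Hence $\delta_c\ge|a|-\|a\|>\|a\|$. Counting open paths gives $\tau_t\le\e^{-\delta_ct}\e^{ta}$ entrywise. By the Cauchy--Schwarz inequality, the integrand in (G2) is at most $\e^{-2(\delta_c-\|a\|)(s+t)}$.
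\end{proof}

Every finitely generated non-amenable group carries models of type (iii). Indeed, let $\mu$ be a symmetric probability measure whose support is a finite generating set containing $o$. By Kesten's theorem \cite{Kesten}, its convolution operator has norm less than one. For large $n$, any choice of brood rates with $a(o,z)=\mu^{*n}(z)$ for $z\ne o$ then satisfies $\|a\|<|a|/2$.

\end{document}
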